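\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\title{Asymptotics of $L^r$ Christoffel functions at boundary points without the Szeg\H{o} condition}
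\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every regular measure on a Jordan region with rectifiable boundary and every $0<r<\infty$, we find the asymptotics of the $L^r$ Christoffel function at almost every boundary point. No Szeg\H{o} condition, global or local, is assumed. In particular, the theorem of M\'at\'e, Nevai and Totik on the unit circle holds as soon as the density is positive almost everywhere. On the real line we treat all compactly supported measures: almost everywhere on the support of the absolutely continuous part, the Christoffel--Darboux kernel grows exactly linearly, at a rate given by the limiting density of zeros whenever the zeros have a limit distribution. The proofs rest on a weak type maximal inequality for Christoffel functions.
\end{abstract}

\section{Introduction}
This paper concerns Christoffel functions at points of the support of the measure. Let $\mu$ be a finite positive Borel measure on a compact set $K\subset\C$, and write $\cP_n$ for the polynomials of degree at most $n$. For $z_0\in\C$ and $0<r<\infty$ put
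\begin{equation}\label{eq:def}
\lambda_n(\mu,z_0,r)=\inf\Big\{\int|P|^r\,d\mu:\ P\in\cP_n,\ P(z_0)=1\Big\}.
\end{equation}
If $p_j(z)=\kappa_jz^j+\cdots$ are the orthonormal polynomials of $\mu$ and $k_n(z,w)=\sum_{j=0}^np_j(z)\overline{p_j(w)}$ is the Christoffel--Darboux kernel, then $\lambda_n(\mu,z_0,2)=1/k_n(z_0,z_0)$. We denote by $\omega$ the equilibrium measure of $K$ and by $g$ its Green function with pole at infinity, viewed as a nonnegative subharmonic function on $\C$. For potential theory we refer to \cite{Ran}.

Buchecker, Eichinger and Zinchenko \cite{BEZ} solved the asymptotic problem for \eqref{eq:def} when $K$ is bounded by a $C^{1+}$ Jordan curve and $z_0\notin K$. They showed that $e^{nrg(z_0)}\lambda_n(\mu,z_0,r)$ tends to the geometric mean of the density of $\mu$ with respect to harmonic measure at $z_0$. The corresponding sup-norm problem has since been studied on circular and analytic arcs \cite{CERZ,BERW}.

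When $z_0$ lies on the boundary the question is of a different nature. It is known as Szeg\H{o}'s extremum problem, and the central result is due to M\'at\'e, Nevai and Totik \cite{MNT}. If $d\mu=f\,d\omega+d\mu_s$ is the Lebesgue decomposition of a measure on the unit circle, then
\begin{equation}\label{eq:MNT}
\lim_{n\to\infty}n\lambda_n(\mu,z_0,2)=f(z_0)\quad\text{for a.e.\ }z_0,
\end{equation}
provided that the Szeg\H{o} condition $\int\log f\,d\omega>-\infty$ holds. There are versions for regular measures on the circle \cite{Fin}, on compact subsets of the real line \cite{Tot00} and on systems of smooth curves and arcs \cite{Tot13,Tot14}. For $r\ne2$ on the circle, see Levin and Lubinsky \cite{LL}. All of these require at least that $\log f$ be integrable on an arc around $z_0$.

Unlike the limit at exterior points, the right-hand side of \eqref{eq:MNT} does not involve $\log f$, so one may ask whether this hypothesis is needed. To our knowledge the question has remained open even for $r=2$ on the circle or an interval with $f>0$ almost everywhere. In that situation convergence in the mean is known; see Simon \cite{Sim}. For general measures on the real line even the order of magnitude was not known. Last and Simon \cite{LS} showed that $\liminf k_n(x,x)/n<\infty$ almost everywhere on the support of the absolutely continuous part, while the Borel--Cantelli lemma gives only $k_n(x,x)=O(n\log^{1+\eps}n)$. Avila, Last and Simon \cite{ALS} found the limit of $k_n(x,x)/n$ for ergodic Jacobi matrices. Eichinger, Luki\'c and Simanek \cite{ELS} proved sine kernel universality at almost every such point for all measures, but on the scale $1/k_n(x,x)$, whose size their theorem does not determine.

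We show that the Szeg\H{o} condition can be dropped, together with the smoothness of the curve.

\begin{definition}
The measure $\mu$ is \emph{regular on $K$} if $\sup_K|P|\le e^{o(n)}\|P\|_{L^2(\mu)}$ uniformly for $P\in\cP_n$. For $0<r<\infty$ we set
\[
\cE_r=\inf\Big\{\int_\R|F(t)|^r\,dt:\ F\text{ entire},\ F(0)=1,\ \sup_{\zeta\in\C}|F(\zeta)|e^{-\pi|\im\zeta|}<\infty\Big\}.
\]
\end{definition}

The number $\cE_r\in(0,\infty)$ is the constant appearing in \cite{LL}, and $\cE_2=1$ by the Paley--Wiener theorem. On a Jordan region, every measure whose density with respect to $\omega$ is positive $\omega$-a.e.\ is regular \cite[Theorems 3.2.3 and 4.1.1]{ST}.

\begin{theorem}\label{thm:jordan}
Let $K$ be a compact set bounded by a rectifiable Jordan curve $\Gamma$, and let $d\mu=f\,d\omega+d\mu_s$, with $\mu_s\perp\omega$, be regular on $K$. Then for every $0<r<\infty$,
\[
\lim_{n\to\infty}n\lambda_n(\mu,z_0,r)=\cE_r\,f(z_0)\quad\text{for $\omega$-a.e.\ }z_0\in\Gamma.
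\]
In particular this holds whenever $f>0$ $\omega$-a.e.
\end{theorem}

The set $K$ can be much more general. From now on $\Gamma$ is any rectifiable Jordan curve or arc and $s$ is arc length on $\Gamma$. For a finite measure $\tau$ on $\C$ we write $\tau'$ for the density of its absolutely continuous part with respect to $s$. Let $D(a,t)$ be the open disc with center $a$ and radius $t$. A compact set $K$ with more than one point is \emph{uniformly perfect} if, for some $c>0$,
\begin{equation}\label{eq:up}
\capa\big(K\cap\overline{D(a,t)}\big)\ge ct,\qquad a\in K,\quad 0<t\le\diam K;
\end{equation}
see \cite{Pom}. Every finite union of nondegenerate continua has this property, so arcs and systems of curves and arcs are included.

\begin{theorem}\label{thm:general}
Let $K$ be uniformly perfect, let $\mu$ be regular on $K$, and let $0<r<\infty$. Then for $s$-a.e.\ $z_0\in\Gamma$ with $\omega'(z_0)>0$,
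\begin{equation}\label{eq:main}
\lim_{n\to\infty}n\lambda_n(\mu,z_0,r)=\cE_r\,\frac{\mu'(z_0)}{\omega'(z_0)}.
\end{equation}
\end{theorem}

Remark \ref{rem:shield} shows that the assumption on $K$ cannot simply be omitted. We make no claim about the part of $\omega$ that is not carried by rectifiable curves. The proof also describes the extremal polynomials near $z_0$.

\begin{corollary}\label{cor:local}
In the setting of Theorem \ref{thm:general}, the following holds for $s$-a.e.\ $z_0$ with $\omega'(z_0)\mu'(z_0)>0$. Let $\xi$ be a unit tangent to $\Gamma$ at $z_0$, put $z_n(\zeta)=z_0+\xi\zeta/(n\omega'(z_0))$, and let $P_n$ be minimizers in \eqref{eq:def}. Then every subsequence has a further subsequence along which, locally uniformly,
\[
P_n(z_n(\zeta))\to e^{i\beta\zeta}F(\zeta),\qquad
\frac{k_n(z_n(\zeta),z_n(\eta))}{k_n(z_0,z_0)}\to e^{i\beta(\zeta-\bar\eta)}\,\frac{\sin\pi(\zeta-\bar\eta)}{\pi(\zeta-\bar\eta)},
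\]
where $\beta\in[-\pi,\pi]$ and $F$ is extremal for $\cE_r$.
\end{corollary}

For real arguments the exponential factor cancels in correlation determinants. Thus bulk universality holds almost everywhere on rectifiable curves.

The difficult half of \eqref{eq:main} is the lower bound, and we prove it for every measure in the plane. The Riesz measure of a subharmonic function $W$ is $\frac1{2\pi}\Delta W$, and $W^*$ denotes upper semicontinuous regularization.

\begin{theorem}\label{thm:lower}
Let $\mu$ be a finite measure with compact support such that $s(\{\mu'>0\})>0$. Let $0<r<\infty$ and let $\cN\subset\N$ be infinite. Then
\begin{equation}\label{eq:L}
L=\Big(\limsup_{n\in\cN}\frac1{rn}\log\frac1{\lambda_n(\mu,\cdot,r)}\Big)^*
\end{equation}
is nonnegative and subharmonic on $\C$, and its Riesz measure $\nu$ has mass at most one. For $s$-a.e.\ $z_0$ with $\mu'(z_0)>0$,
\[
\limsup_{n\in\cN}\frac{\cE_r\,\mu'(z_0)}{n\lambda_n(\mu,z_0,r)}\le\nu'(z_0)<\infty.
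\]
\end{theorem}

We now turn to the real line, where for $r=2$ a matching bound holds with no assumption on the measure. Write $d\mu=w\,dx+d\mu_s$ and $\Sigma=\{w>0\}$, and let $\nu_n$ be the normalized zero counting measure of $p_n$.

\begin{theorem}\label{thm:line}
Let $\mu$ be a finite measure with compact infinite support in $\R$. If $\nu_n\to\nu$ weak$^*$ along an infinite set $\cN\subset\N$, then
\begin{equation}\label{eq:line}
\lim_{n\in\cN}\frac{w(x)\,k_n(x,x)}{n}=\nu'(x)\quad\text{for a.e.\ }x\in\Sigma.
\end{equation}
\end{theorem}

Recall that a measure with support $K$ belongs to the class $\mathbf{Reg}$ of \cite{ST} if $\kappa_n^{1/n}\to1/\capa K$.

\begin{corollary}\label{cor:line}
Let $\mu$ have compact support $K\subset\R$ and suppose that $\Sigma$ has positive measure. The following hold for a.e.\ $x\in\Sigma$.
\begin{enumerate}
\item[(a)] The sequence $k_n(x,x)/n$ is bounded above and bounded away from zero. Every solution $(y_j)$ of the three-term recurrence at $x$ satisfies $\sum_{j\le n}|y_j|^2=O(n)$.
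\item[(b)] If $\mu\in\mathbf{Reg}$, then $w(x)k_n(x,x)/n\to\omega'(x)$. Otherwise $\limsup_n w(x)k_n(x,x)/n>\omega'(x)$.
\end{enumerate}
\end{corollary}

Part (a) replaces the lower limit in the theorem of Last and Simon by a supremum. The averaging cannot be removed, by Avila's counterexample to the Schr\"odinger conjecture \cite{Avi}. Part (b) removes the local Szeg\H{o} condition from Totik's theorem \cite{Tot00}, applies to sets with empty interior, and shows that regularity is exactly the right hypothesis. Moreover, \eqref{eq:line} identifies the scale in the universality theorem of \cite{ELS} as $1/(n\nu'(x))$.

The proof in \cite{MNT} uses the outer function with modulus $\sqrt f$, which is not available to us. Instead we combine the Christoffel functions of all degrees into one subharmonic function whose Riesz measure has mass at most one. A covering argument for this single measure controls all degrees at once and gives a weak type bound for $\sup_n1/(n\lambda_n)$. This step is the main new ingredient; its iteration is modeled on the good-$\lambda$ method of Burkholder and Gundy \cite{BG}. The sharp constant then comes from rescaling. The use of normal families and Paley--Wiener spaces goes back to Lubinsky \cite{Lub}, rescaling combined with $\bar\partial$-estimates is familiar from Bergman kernel asymptotics \cite{Ber}, and the rescaling of Stieltjes transforms in the last section is borrowed from \cite{ELS}.

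Section \ref{s2} contains the maximal inequality and Section \ref{s3} the proof of Theorem \ref{thm:lower}. Theorems \ref{thm:jordan} and \ref{thm:general} and Corollary \ref{cor:local} are proved in Section \ref{s4}. Section \ref{s5} deals with the real line.

\section{A maximal inequality}\label{s2}
We begin with two standard facts. First, let $W\ge0$ be subharmonic on $\C$ with Riesz measure $\nu$. Then
\begin{equation}\label{eq:jensen}
W(z_0)=0\ \text{ and }\ \nu(D(z_0,t))\le At\ \text{ for all }t>0\quad\Longrightarrow\quad W(z)\le6A|z-z_0|.
\end{equation}
Indeed, by Jensen's formula the mean of $W$ over the circle with center $z_0$ and radius $2|z-z_0|$ is at most $2A|z-z_0|$, and the Poisson kernel for the point $z$ is at most $3$.

Second, $\Gamma$ has a unit tangent $\xi=\xi(z_0)$ at $s$-a.e.\ point $z_0$. For a finite measure $\tau$ on $\C$ put $\tau_{z_0,t}(X)=t^{-1}\tau(z_0+t\xi X)$. We call $z_0$ a \emph{Lebesgue point} of $\tau$ if $\tau'(z_0)<\infty$ and, as $t\to0$, the measures $\tau_{z_0,t}$ converge vaguely to $\tau'(z_0)$ times Lebesgue measure on $\R$. For $\tau=s$ this holds $s$-a.e.\ by rectifiability. It then holds $s$-a.e.\ for every $\tau$ by the Besicovitch differentiation theorem; see \cite[Chapters 2 and 16]{Mat}. At a Lebesgue point,
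\begin{equation}\label{eq:density}
\lim_{t\to0}\frac{\tau(D(z_0,t))}{t}=2\tau'(z_0),\qquad \sup_{t>0}\frac{\tau(D(z_0,t))}{t}<\infty.
\end{equation}

We also need the following form of the two constants theorem.

\begin{lemma}\label{lem:two}
For every $B>0$ there is $\theta\in[\frac12,1)$ with the following property. Let $\tau$ be a probability measure on $\overline{D(z_0,t)}$ such that $\int\log\frac t{|z-a|}\,d\tau(z)\le B$ for all $a\in\C$. If $u$ is subharmonic and $u\le M$ on $D(z_0,2t)$, then
\[
\sup_{D(z_0,t)}u\le\theta M+(1-\theta)\int u\,d\tau.
\]
\end{lemma}
\begin{proof}
We may take $z_0=0$, $t=1$ and $u\not\equiv-\infty$. With $v=M-u$, it suffices to find $C_0=C_0(B)\ge2$ such that $\int v\,d\tau\le C_0v(z)$ for $|z|<1$, since we can then put $\theta=1-1/C_0$.

By the Riesz decomposition it is enough to treat nonnegative harmonic functions on $D(0,2)$ and the Green functions $G(\cdot,a)$ of that disc. Harnack's inequality covers the harmonic functions, and also $G(\cdot,a)$ for $|a|>3/2$. If $|a|\le3/2$, then $G(z,a)$ is bounded below on $|z|\le1$ by a positive absolute constant, while $G(z,a)\le\log(4/|z-a|)$ gives $\int G(\cdot,a)\,d\tau\le B+\log4$.
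\end{proof}

Let $\mu$ have compact infinite support and fix $0<r<\infty$. For $n\ge1$ define
\begin{equation}\label{eq:un}
u_n(z)=\frac1r\log\frac1{n\lambda_n(\mu,z,r)}=\max\Big\{\log|P(z)|:\ P\in\cP_n,\ n\int|P|^r\,d\mu\le1\Big\}.
\end{equation}
The admissible polynomials form a compact subset of $\cP_n$ that contains nonzero constants. Hence $u_n$ is continuous and subharmonic, and $u_n(z)\le n\log^+|z|+C_n$.

\begin{theorem}\label{thm:max}
Let $0\le\mu_0\le\mu$ be a measure, $F$ a bounded Borel set and $B\ge1$. Suppose that
\[
\mu_0(D(a,t))\le Bt\quad(a\in\C,\ t>0),\qquad \mu_0(D(z,t))\ge t/B\quad(z\in F,\ 0<t\le1).
\]
Then there are constants $C$ and $\Lambda_0$, depending only on $B$ and $r$, such that
\[
\mu_0\Big(\Big\{z\in F:\ \sup_{n\ge1}u_n(z)>\Lambda\Big\}\Big)\le Ce^{-r\Lambda},\qquad\Lambda\ge\Lambda_0.
\]
\end{theorem}
\begin{proof}
Fix $N\in\N$, and put $U=\max_{n\le N}u_n$ and $d(\Lambda)=\mu_0(F\cap\{U>\Lambda\})$. Let $\theta$ be given by Lemma \ref{lem:two} for the constant $B^2$, and set
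\[
c=\frac{13}{1-\theta},\qquad\Lambda_0=c+\frac1r\log B.
\]
For $\Lambda\ge\Lambda_0$ let $A=B^{-1}e^{r(\Lambda-c)}\ge1$, and consider
\[
W=\max_{n\le N}\frac{(u_n-\Lambda)^+}{n}.
\]
This function is nonnegative and subharmonic, and $W\le\log^+|z|+O(1)$. Its Riesz measure $\nu$ therefore has mass at most one.

Let $X$ be the set of points $z$ such that $\nu(D(z,t))>At$ for some $t>0$. Such radii are smaller than $1/A$. By the Vitali covering lemma there are disjoint discs $D(z_i,t_i)$ of this kind with $X\subset\bigcup_iD(z_i,5t_i)$. Hence
\begin{equation}\label{eq:X}
\mu_0(X)\le5B\sum_it_i\le\frac{5B}A.
\end{equation}

We claim that
\begin{equation}\label{eq:improve}
z_0\in F\setminus X\ \text{ and }\ U(z_0)\le\Lambda\quad\Longrightarrow\quad U(z_0)\le\Lambda-1.
\end{equation}
At such a point $W(z_0)=0$, so $W(z)\le6A|z-z_0|$ by \eqref{eq:jensen}. Let $n\le N$, let $P$ be admissible in \eqref{eq:un}, and put $t=1/(An)\le1$. Then
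\[
\log|P|\le u_n\le\Lambda+nW\le\Lambda+12\quad\text{on }D(z_0,2t).
\]
Let $\tau$ be the restriction of $\mu_0$ to $D(z_0,t)$, normalized to have mass one. Then $\tau\le(B/t)\mu_0$, and for all $a\in\C$,
\[
\int\log\frac t{|z-a|}\,d\tau(z)\le\int_0^t\tau(D(a,\delta))\frac{d\delta}\delta\le B^2.
\]
By Jensen's inequality,
\[
\int\log|P|\,d\tau\le\frac1r\log\int|P|^r\,d\tau\le\frac1r\log\frac B{tn}=\frac1r\log(AB)=\Lambda-c.
\]
Lemma \ref{lem:two} now gives $\log|P(z_0)|\le\theta(\Lambda+12)+(1-\theta)(\Lambda-c)\le\Lambda-1$. This proves \eqref{eq:improve}.

From \eqref{eq:X} and \eqref{eq:improve} we obtain
\[
d(\Lambda-1)\le d(\Lambda)+5B^2e^{rc}e^{-r\Lambda},\qquad\Lambda\ge\Lambda_0.
\]
Since $U$ is bounded on $F$, we have $d(\Lambda)=0$ for large $\Lambda$. Summing a geometric series yields $d(\Lambda)\le Ce^{-r\Lambda}$ for $\Lambda\ge\Lambda_0$, with $C$ independent of $N$. Now let $N\to\infty$.
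\end{proof}

\begin{corollary}\label{cor:finite}
We have $\sup_nu_n(z_0)<\infty$ for $s$-a.e.\ $z_0\in\Gamma$ with $\mu'(z_0)>0$.
\end{corollary}
\begin{proof}
For $j\in\N$ let $E_j$ be the set of $z\in\Gamma$ such that $\mu'(z)\ge1/j$ and $s(D(z,t))\le jt$ for all $t>0$. By \eqref{eq:density} these sets cover $s$-almost all of $\{\mu'>0\}$.

Fix $j$ and put $\mu_0=j^{-1}s|_{E_j}\le\mu$. A disc of radius $t$ that meets $E_j$ lies in a disc of radius $2t$ centered on $E_j$. Thus $\mu_0(D(a,t))\le2t$ for all $a$ and $t$. By \eqref{eq:density} applied to $\mu_0$, the sets
\[
F_B=\{z\in E_j:\ \mu_0(D(z,t))\ge t/B\text{ for }0<t\le1\},\qquad B=2,3,\dots,
\]
cover $s$-almost all of $E_j$. Apply Theorem \ref{thm:max} to each of them.
\end{proof}

\section{The lower bound}\label{s3}
In this section we turn Corollary \ref{cor:finite} into a sharp estimate. We first determine the behavior of a nonnegative subharmonic function near a typical zero on $\Gamma$.

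\begin{lemma}\label{lem:blow}
Let $W\ge0$ be subharmonic on $\C$ with finite Riesz measure $\nu$. Let $z_0$ be a Lebesgue point of $\nu$ with $W(z_0)=0$, and put $\rho=\nu'(z_0)$. Then $W(z)\le C|z-z_0|$ on $\C$. Every sequence $t\to0$ has a subsequence along which $t^{-1}W(z_0+t\xi\zeta)$ converges in $L^1_{\rm loc}$ to a function of the form
\begin{equation}\label{eq:H}
H(\zeta)=\pi\rho\,|\im\zeta|+b\im\zeta,\qquad|b|\le\pi\rho.
\end{equation}
\end{lemma}
\begin{proof}
The bound follows from \eqref{eq:jensen} and \eqref{eq:density}. The rescaled functions are subharmonic and lie between $0$ and $C|\zeta|$. Hence a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $H$ with the same bounds.

The Riesz measures of the rescaled functions are $\nu_{z_0,t}$. So the Riesz measure of $H$ is $\rho$ times Lebesgue measure on $\R$, which is also the Riesz measure of $\pi\rho|\im\zeta|$. The difference of these two functions is harmonic and $O(|\zeta|)$, and hence real linear. Since $H\ge0$, it equals $b\im\zeta$ with $|b|\le\pi\rho$.
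\end{proof}

For $H$ as in \eqref{eq:H}, let $\cB_H$ be the space of entire functions $\psi$ with $\sup|\psi|e^{-H}<\infty$, and put
\[
\cE_r(H,a)=\inf\Big\{\int_\R|\psi|^r\,dt:\ \psi\in\cB_H,\ \psi(a)=1\Big\},\qquad a\in\C.
\]
The substitution $\psi(\zeta)=e^{-ib\zeta}F(\rho\zeta)$ shows that
\begin{equation}\label{eq:scale}
\cE_r(H,0)=\cE_r/\rho.
\end{equation}
For $\rho=0$ both sides are infinite, by Liouville's theorem.

\begin{proposition}\label{prop:lower}
Under the assumptions of Theorem \ref{thm:lower}, the function $L$ is nonnegative and subharmonic, and $\nu(\C)\le1$. For $s$-a.e.\ $z_0$ with $\mu'(z_0)>0$, the point $z_0$ is a Lebesgue point of $\mu$ and $\nu$, $L(z_0)=0$, and the following is true.

Let $\cM\subset\cN$ be an infinite set along which $nL(z_0+\xi\zeta/n)\to H$ in $L^1_{\rm loc}$. If $P_n\in\cP_n$ and $n\int|P_n|^r\,d\mu\le1$, then the functions $\psi_n(\zeta)=P_n(z_0+\xi\zeta/n)$, $n\in\cM$, are locally uniformly bounded, and every subsequential limit $\psi$ satisfies
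\begin{equation}\label{eq:limit}
\psi\in\cB_H,\qquad\mu'(z_0)\int_\R|\psi|^r\,dt\le1.
\end{equation}
Consequently, for every $a\in\C$,
\begin{equation}\label{eq:lower}
\liminf_{n\in\cM}n\lambda_n(\mu,z_0+\xi a/n,r)\ge\mu'(z_0)\,\cE_r(H,a).
\end{equation}
\end{proposition}
\begin{proof}
By Corollary \ref{cor:finite}, the compact sets $F=\{z\in\Gamma:\sup_nu_n(z)\le\Lambda\}$, $\Lambda\in\N$, cover $s$-almost all of $\{\mu'>0\}$. Fix $\Lambda$ with $s(F)>0$. It suffices to consider points of $F$.

Polar sets have zero length, so $F$ is not polar. The Bernstein--Walsh inequality gives $u_n\le\Lambda+ng_F$, where $g_F\le\log^+|z|+O(1)$ is the Green function of $F$. By the Brelot--Cartan theorem \cite[Section 3.4]{Ran}, the function $L$ and the functions
\[
W_N=\Big(\sup_{n\in\cN,\ n\ge N}\frac{(u_n-\Lambda)^+}n\Big)^*,\qquad N\in\N,
\]
are subharmonic, and the regularization changes them only on polar sets. In particular $W_N=0$ $s$-a.e.\ on $F$. Since $\lambda_n\le\mu(\C)$, we have $\liminf u_n/n\ge0$, and so $L\ge0$. For the same reason the decreasing limit of the $W_N$ agrees with $L$ off a polar set, and hence everywhere. The Riesz measures $\tau_N$ of $W_N$ therefore converge vaguely to $\nu$, and all these measures have mass at most one.

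Put $h=\inf_N\tau_N'$. Then $d\tau_N\ge h\,ds$ for every $N$. This inequality survives in the vague limit, so
\begin{equation}\label{eq:inf}
\inf_N\tau_N'\le\nu'\quad s\text{-a.e.}
\end{equation}
Now let $z_0\in F$ be a Lebesgue point of $\mu$, $\nu$ and all $\tau_N$, at which \eqref{eq:inf} holds and all $W_N$ vanish. Then $L(z_0)=0$ as well. For $n\in\cM$ with $n\ge N$,
\begin{equation}\label{eq:major}
\log|\psi_n(\zeta)|\le\Lambda+nW_N(z_0+\xi\zeta/n).
\end{equation}
Taking $N=1$ and using Lemma \ref{lem:blow}, we get $|\psi_n(\zeta)|\le e^{\Lambda+C|\zeta|}$.

Suppose that $\psi_n\to\psi$ along a subsequence, and fix $N$. Along a further subsequence the last term in \eqref{eq:major} converges, in $L^1_{\rm loc}$ and almost everywhere, to a function $H_N$ of the form \eqref{eq:H} with $\rho=\tau_N'(z_0)$. Hence $\log|\psi|\le\Lambda+H_N$. Since $W_N\ge L$, we have $H_N\ge H$. In view of the form of these two functions, this implies
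\[
H_N(\zeta)\le H(\zeta)+H_N(\bar\zeta)-H(\bar\zeta)+H_N(\zeta)-H(\zeta)=H(\zeta)+2\pi\big(\tau_N'(z_0)-\nu'(z_0)\big)|\im\zeta|.
\]
Taking the infimum over $N$ and using \eqref{eq:inf}, we find $\log|\psi|\le\Lambda+H$. Thus $\psi\in\cB_H$. The integral bound in \eqref{eq:limit} follows from $\int|\psi_n|^r\,d\mu_{z_0,1/n}=n\int|P_n|^r\,d\mu\le1$ and the vague convergence of $\mu_{z_0,1/n}$.

Finally, choose $P_n$ extremal in \eqref{eq:un} at the point $z_0+\xi a/n$. There is a limit $\psi$ with
\[
|\psi(a)|^r=\limsup_{n\in\cM}\frac1{n\lambda_n(\mu,z_0+\xi a/n,r)}.
\]
If $\psi(a)=0$, then \eqref{eq:lower} is trivial. Otherwise it follows from \eqref{eq:limit} by testing $\cE_r(H,a)$ with $\psi/\psi(a)$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:lower}]
Let $z_0$ be as in Proposition \ref{prop:lower}. By Lemma \ref{lem:blow}, every infinite subset of $\cN$ contains a set $\cM$ to which the proposition applies, with $\rho=\nu'(z_0)$. Now use \eqref{eq:lower} with $a=0$, together with \eqref{eq:scale}.
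\end{proof}

\section{Asymptotics in the plane}\label{s4}
For the upper bound we construct polynomials with a prescribed scaling limit. Regularity of the measure plays no role here.

Let $K$ be uniformly perfect, $a\in K$ and $t\le\diam K$. By \eqref{eq:up} and Frostman's theorem, the equilibrium measure of $K\cap\overline{D(a,t)}$ satisfies the hypothesis of Lemma \ref{lem:two} with a constant depending only on $K$. The integral of $g$ against this measure is zero, so $\sup_{D(a,t)}g\le\theta\sup_{D(a,2t)}g$. Writing $\theta=2^{-\alpha}$ with $0<\alpha\le1$ and iterating, we get
\begin{equation}\label{eq:holder}
\sup_{D(a,\delta)}g\le2\Big(\frac\delta t\Big)^\alpha\sup_{D(a,t)}g,\qquad a\in K,\quad0<\delta\le t\le2\diam K.
\end{equation}
In particular $g=0$ on $K$.

We use H\"ormander's theorem \cite[Theorem 4.4.2]{Hor} in the following form, where $dA$ is area measure. If $\phi$ is subharmonic on $\C$ and the right-hand side below is finite, then the equation $\bar\partial v=q$ has a solution with
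\begin{equation}\label{eq:hor}
\int\frac{|v|^2e^{-2\phi}}{(1+|\zeta|^2)^2}\,dA\le\int|q|^2e^{-2\phi}\,dA.
\end{equation}

\begin{proposition}\label{prop:upper}
Let $K$ be uniformly perfect and let $\mu$ be a finite measure on $K$. Let $z_0$ be a Lebesgue point of $\mu$ and $\omega$ with $\rho=\omega'(z_0)>0$. Suppose that $\phi_n(\zeta)=ng(z_0+\xi\zeta/n)$ converges to $H$ in $L^1_{\rm loc}$ along an infinite set $\cM$. Then for every $a\in\C$,
\[
\limsup_{n\in\cM}n\lambda_n(\mu,z_0+\xi a/n,r)\le\mu'(z_0)\,\cE_r(H,a).
\]
\end{proposition}
\begin{proof}
Since $\omega'(z_0)>0$, we have $z_0\in K$ and $g(z_0)=0$. By Lemma \ref{lem:blow}, $H$ has the form \eqref{eq:H} and $0\le\phi_n\le C|\zeta|$. Below, $n\in\cM$ is large and constants do not depend on $n$.

\emph{Step 1: a rapidly decaying test function.} Choose $l\in\N$ with $r(l-1-1/\alpha)>1$. Put $\gamma=\pi\rho/(l+1)$ and
\[
h(\zeta)=e^{-ib\zeta}\Big(\frac{\sin\gamma\zeta}{\gamma\zeta}\Big)^{l+1}.
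\]
Then $h(0)=1$, $|h|\le1$ on $\R$, and $|h|\le C(1+|\zeta|)^{-l-1}e^{H}$. Suitable multiples of $h(\eps\zeta)$ show that $\cE_r(H,a)<\infty$. Let $\psi_0\in\cB_H\cap L^r(\R)$ with $\psi_0(a)=1$. For small $\eps>0$ put $\psi(\zeta)=\psi_0((1-\eps)\zeta)h(\eps\zeta)$. Then
\begin{equation}\label{eq:test}
\int_\R|\psi|^r\,dt\le\frac1{1-\eps}\int_\R|\psi_0|^r\,dt,\qquad\psi(a)\to1\quad(\eps\to0).
\end{equation}
Fix $\eps$ with $\psi(a)\ne0$. The function $Q(\zeta)=\zeta^l\psi(\zeta)$ satisfies $|Q|\le C(1+|\zeta|)^{-1}e^H$.

\emph{Step 2: polynomial approximation of $Q$.} Let $0\le\chi\le1$ be smooth, equal to $1$ on $D(0,1)$ and supported in $D(0,2)$, and put $\chi_R(\zeta)=\chi(\zeta/R)$. Since $\phi_n$ and $H$ are nonnegative, $e^{-2\phi_n}\to e^{-2H}$ in $L^1_{\rm loc}$. Hence, for fixed $R\ge1$,
\[
\lim_n\int|Q\,\bar\partial\chi_R|^2e^{-2\phi_n}\,dA\le\frac C{R^2},\qquad
\lim_n\int\frac{|Q\chi_R|^2e^{-2\phi_n}}{(1+|\zeta|^2)^2}\,dA\le C,
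\]
with $C$ independent of $R$. Choose $R=R_n\to\infty$ so slowly that the first integral tends to zero and the second stays bounded. Let $v_n$ solve $\bar\partial v_n=Q\,\bar\partial\chi_{R_n}$ with the bound \eqref{eq:hor} for $\phi=\phi_n$. Then $Q_n=Q\chi_{R_n}-v_n$ is entire and
\begin{equation}\label{eq:Qn}
\int\frac{|Q_n|^2e^{-2\phi_n}}{(1+|\zeta|^2)^2}\,dA\le C.
\end{equation}
Because $\phi_n=n\log|\zeta|+O_n(1)$ at infinity, \eqref{eq:Qn} forces $Q_n\in\cP_n$. On any fixed disc, $v_n$ is holomorphic for large $n$ and tends to zero in $L^2$. Therefore $Q_n\to Q$ locally uniformly.

\emph{Step 3: growth on $K$.} Let $K^{(n)}=\{\zeta:z_0+\xi\zeta/n\in K\}$. Take $\zeta\in K^{(n)}$ and put $T=1+|\zeta|$. Then $T/n\le2\diam K$, and $\phi_n\le CT$ on $D(\zeta,T)$. By \eqref{eq:holder}, $\phi_n\le C$ on $D(\zeta,\delta)$ with $\delta=T^{1-1/\alpha}\le1$. The sub-mean value inequality on this disc and \eqref{eq:Qn} give
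\begin{equation}\label{eq:growth}
|Q_n(\zeta)|\le C\delta^{-1}T^2=C(1+|\zeta|)^{1+1/\alpha},\qquad\zeta\in K^{(n)}.
\end{equation}

\emph{Step 4: dividing out zeros.} By Hurwitz's theorem, $Q_n$ has $l$ zeros $\zeta_{1,n},\dots,\zeta_{l,n}$, counted with multiplicity, that tend to $0$. The polynomials $\psi_n=Q_n/\prod_j(\zeta-\zeta_{j,n})$ converge to $\psi$ locally uniformly, by the maximum principle. By \eqref{eq:growth},
\[
|\psi_n(\zeta)|\le C(1+|\zeta|)^{1+1/\alpha-l},\qquad\zeta\in K^{(n)}.
\]
The measure $\mu_{z_0,1/n}$ is carried by $K^{(n)}$, and by \eqref{eq:density} it gives mass at most $CT$ to $D(0,T)$ for every $T>0$. By the choice of $l$, the tails of $\int|\psi_n|^r\,d\mu_{z_0,1/n}$ are uniformly small. Vague convergence therefore yields
\[
n\lambda_n(\mu,z_0+\xi a/n,r)\le\frac1{|\psi_n(a)|^r}\int|\psi_n|^r\,d\mu_{z_0,1/n}\longrightarrow\frac{\mu'(z_0)}{|\psi(a)|^r}\int_\R|\psi|^r\,dt.
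\]
Let $\eps\to0$ using \eqref{eq:test}, and take the infimum over $\psi_0$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorems \ref{thm:jordan} and \ref{thm:general}]
Lemma \ref{lem:blow}, Proposition \ref{prop:upper} and \eqref{eq:scale} show that
\begin{equation}\label{eq:upper}
\limsup_{n\to\infty}n\lambda_n(\mu,z_0,r)\le\cE_r\,\frac{\mu'(z_0)}{\omega'(z_0)}
\end{equation}
for $s$-a.e.\ $z_0$ with $\omega'(z_0)>0$. This settles the points where $\mu'(z_0)=0$.

For the remaining points we apply Theorem \ref{thm:lower} with $\cN=\N$. It suffices to check that $L=g$, since then $\nu=\omega$. Regularity implies $\sup_K|P|\le e^{o(n)}\|P\|_{L^r(\mu)}$ for $P\in\cP_n$. For $r\ge2$ this follows from H\"older's inequality, and for $r<2$ from $\int|P|^2\,d\mu\le\sup_K|P|^{2-r}\int|P|^r\,d\mu$. The Bernstein--Walsh inequality then gives $L\le g$. The inequality $L\ge g$ holds for every measure on $K$, as one sees by using Fekete polynomials in \eqref{eq:def}; see \cite[Theorem 5.5.7]{Ran}. This proves Theorem \ref{thm:general}.

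A Jordan region is uniformly perfect. If its boundary $\Gamma$ is rectifiable, then $\omega$ and $s$ are mutually absolutely continuous by the theorem of F.\ and M.\ Riesz, and $f=\mu'/\omega'$ almost everywhere. Theorem \ref{thm:jordan} follows.
\end{proof}

\begin{proof}[\bfseries Proof of Corollary \ref{cor:local}]
Take $z_0$ at which Propositions \ref{prop:lower} and \ref{prop:upper} apply for both exponents $r$ and $2$. Pass to a subsequence with $\phi_n\to H$, and put $\beta=-b/\rho$.

By \eqref{eq:main}, $n\int|P_n|^r\,d\mu\to\cE_r\mu'(z_0)/\rho\in(0,\infty)$. Apply Proposition \ref{prop:lower} to the suitably normalized $P_n$. Along a further subsequence, $P_n(z_0+\xi\zeta/n)$ converges to some $\psi\in\cB_H$ with $\psi(0)=1$ and $\int_\R|\psi|^r\,dt\le\cE_r/\rho$. Thus $\psi(\zeta)=e^{-ib\zeta}F(\rho\zeta)$ with $F$ extremal for $\cE_r$.

By the Paley--Wiener theorem, $\cB_H\cap L^2(\R)$ is a Hilbert space with reproducing kernel
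\[
k_H(\zeta,\eta)=e^{-ib(\zeta-\bar\eta)}\,\frac{\sin\pi\rho(\zeta-\bar\eta)}{\pi(\zeta-\bar\eta)},
\]
and $\cE_2(H,a)=1/k_H(a,a)$. The two propositions therefore give
\[
\frac{\mu'(z_0)}n\,k_n(z_0+\xi\zeta/n,\,z_0+\xi\eta/n)\to k_H(\zeta,\eta)
\]
when $\zeta=\eta$. The left-hand side is holomorphic in $(\zeta,\bar\eta)$. It is locally uniformly bounded, by Proposition \ref{prop:lower} and the Cauchy--Schwarz inequality. Such functions are determined by their values for $\zeta=\eta$, so the convergence holds locally uniformly on $\C^2$. Rescaling by $\rho$ finishes the proof.
\end{proof}

\begin{remark}\label{rem:shield}
Theorem \ref{thm:general} fails for general compact sets. Let $\tau_j$ be the uniform probability measure on $j^3+1$ equally spaced points of the circle $|z|=1+1/j$. Let $\omega$ be normalized arc length on the unit circle, and put $\mu=\omega+\sum_{j\ge1}2^{-j}\tau_j$. The equilibrium measure of the support $K$ of $\mu$ is $\omega$.

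For $P\in\cP_n$ with $\|P\|_{L^2(\mu)}=1$, at an atom of $\tau_j$ we have
\[
|P|^2\le\min\{2^j(j^3+1),\,(n+1)e^{2n/j}\}\le e^{O(\sqrt n)}.
\]
Hence $\mu$ is regular on $K$. On the other hand, the monomials of degree at most $j^3$ are orthogonal for $\omega+2^{-j}\tau_j\le\mu$. For $|z|=1$ this gives
\[
k_{j^3}(z,z)\le\sum_{l\ge0}\frac1{1+2^{-j}(1+1/j)^{2l}}\le\sum_{l\ge0}\frac1{1+2^{-j}4^{l/j}}=O(j^2).
\]
Thus $\limsup_nn\lambda_n(\mu,z,2)=\infty$ at every point of the unit circle.
\end{remark}

\section{Measures on the real line}\label{s5}
In this section $r=2$, $\Gamma$ is a compact interval containing the support of $\mu$, and $\xi=1$. We abbreviate $\lambda_n(z)=\lambda_n(\mu,z,2)$ and assume that $\Sigma$ has positive measure, as otherwise there is nothing to prove. We first identify the function $L$.

\begin{lemma}\label{lem:dos}
Suppose that $\nu_n\to\nu$ along $\cN$, and let $L$ be given by \eqref{eq:L}. Then $c=\lim_{n\in\cN}\frac1n\log\kappa_n$ exists and is finite, and $L(z)=c+\int\log|z-t|\,d\nu(t)$. Along $\cN$ we have $\frac1{2n}\log k_n(z,z)\to L(z)$ locally uniformly on $\C\setminus\R$. For a.e.\ $x\in\Sigma$,
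\begin{equation}\label{eq:slope}
\lim_{t\to0^+}t^{-1}L(x+t\zeta)=\pi\nu'(x)\,|\im\zeta|\quad\text{locally uniformly on }\C\setminus\R.
\end{equation}
\end{lemma}
\begin{proof}
The recurrence coefficients $a_n=\kappa_{n-1}/\kappa_n$ are bounded. The Christoffel--Darboux formula gives
\[
|\im z|\,k_{n-1}(z,z)\le a_n|p_n(z)p_{n-1}(z)|\le a_n|p_n(z)|\,k_{n-1}(z,z)^{1/2}.
\]
Hence $|p_n(z)|^2\le k_n(z,z)\le(1+a_n^2|\im z|^{-2})|p_n(z)|^2$. With $V(z)=\int\log|z-t|\,d\nu(t)$, it follows that
\[
\frac1{2n}\log k_n(z,z)=\frac1n\log\kappa_n+V(z)+o(1),\qquad n\in\cN,
\]
locally uniformly off $\R$.

Let $\underline c\le\overline c$ be the lower and upper limits of $\frac1n\log\kappa_n$ along $\cN$. By Proposition \ref{prop:lower}, $L$ is subharmonic. So $\overline c$ is finite, and $L=\overline c+V$ off $\R$, hence everywhere. Since $k_n(z,z)\ge1/\mu(\R)$, we have $\underline c+V\ge0$ off $\R$, hence everywhere. But $L$ vanishes at a.e.\ point of $\Sigma$, so $\underline c=\overline c$.

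Finally apply Lemma \ref{lem:blow} to $L$. The symmetry $L(\bar z)=L(z)$ forces $b=0$, so the limit does not depend on the subsequence. The rescaled functions are harmonic off $\R$, so they converge locally uniformly there.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:line}]
By Lemma \ref{lem:dos}, the Riesz measure of $L$ is $\nu$. Theorem \ref{thm:lower} thus gives $\limsup_{n\in\cN}w(x)k_n(x,x)/n\le\nu'(x)$ for a.e.\ $x\in\Sigma$. It remains to prove that
\begin{equation}\label{eq:goal}
\limsup_{n\in\cN}n\lambda_n(x)\le\frac{w(x)}{\nu'(x)}
\end{equation}
for a.e.\ $x\in\Sigma$ with $\nu'(x)>0$.

Let $m(z)=\int(t-z)^{-1}\,d\mu(t)$. We may assume that \eqref{eq:slope} holds at $x$, that $p_n(x)\ne0$ for all $n$, and that $m$ has a finite nontangential limit $\eta$ at $x$ from the upper half-plane, with $\im\eta=\pi w(x)>0$. Put $\sigma=\pi\nu'(x)>0$.

Let $\mu_n$ be the Gauss type quadrature measure supported on the zeros of $p_n(x)p_{n+1}-p_{n+1}(x)p_n$. It is a positive measure on $\R$, it has the same moments as $\mu$ up to order $2n$, and $\mu_n(\{x\})=\lambda_n(x)$; see \cite[Chapter I]{Fre}. Let $m_n(z)=\int(t-z)^{-1}\,d\mu_n(t)$. For $P\in\cP_n$, the function $(P(t)^2-P(z)^2)/(t-z)$ is a polynomial in $t$ of degree less than $2n$. Therefore
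\[
P(z)^2\big(m(z)-m_n(z)\big)=\int\frac{P(t)^2}{t-z}\,d(\mu-\mu_n)(t).
\]
Since $\int|P|^2\,d\mu_n=\int|P|^2\,d\mu$, minimizing over $P$ with $P(z)=1$ gives
\[
|m(z)-m_n(z)|\le\frac{2\lambda_n(z)}{\im z},\qquad\im z>0.
\]

The function $e_n=(m_n+i)^{-1}-(m+i)^{-1}$ is holomorphic in the upper half-plane and satisfies $|e_n|\le\min\{1,|m-m_n|\}$ there. Thus $h_n=-\frac1{2n}\log|e_n|$ is nonnegative and superharmonic. By Lemma \ref{lem:dos}, $h_n\ge L-o(1)$ locally uniformly in the upper half-plane along $\cN$.

Let $\eps>0$. By \eqref{eq:slope} there is $\delta>0$ such that, for all large $n\in\cN$,
\[
h_n(z)\ge\sigma\im z-\eps\delta\quad\text{on the semicircle }|z-x|=\delta,\ \im z>0.
\]
Indeed, where $\sigma\im z<\eps\delta$ this follows from $h_n\ge0$, and the rest of the semicircle is a compact subset of the upper half-plane. Let $\varpi$ be the harmonic measure of the semicircle in the half-disc. By the minimum principle, $h_n\ge\sigma\im z-\eps\delta\varpi$ in the half-disc. By reflection, $\varpi(z)\le C\im z/\delta$ for $|z-x|\le\delta/2$, with an absolute constant $C$. So $h_n(z)\ge(\sigma-C\eps)\im z$ for such $z$. As $\eps$ was arbitrary,
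\begin{equation}\label{eq:decay}
\limsup_{n\in\cN}|e_n(x+\zeta/n)|\le e^{-2\sigma\im\zeta},\qquad\im\zeta>0.
\end{equation}

Now put $M_n(\zeta)=m_n(x+\zeta/n)$ and $S_n=(M_n-\eta)/(M_n-\bar\eta)$, so that $|S_n|\le1$ in the upper half-plane. The ratio $|z+i|/|z-\bar\eta|$ is bounded there, and $m(x+\zeta/n)\to\eta$. Hence, for each $\zeta$,
\[
|S_n(\zeta)|\le C_\eta\Big|\frac1{M_n(\zeta)+i}-\frac1{\eta+i}\Big|\le C_\eta|e_n(x+\zeta/n)|+o(1).
\]
Choose a subsequence of $\cN$ along which $n\lambda_n(x)$ tends to its upper limit $\ell$ and $S_n$ converges locally uniformly to some $S$. We may assume $0<\ell\le\infty$. By \eqref{eq:decay}, the function $S(\zeta)e^{-2i\sigma\zeta}$ is bounded. Since $|S|\le1$, the Phragm\'en--Lindel\"of principle gives $|S(\zeta)|\le e^{-2\sigma\im\zeta}$.

On the other hand, the atom of $\mu_n$ at $x$ gives $\im M_n(iy)\ge n\lambda_n(x)/y$ for $y>0$. Therefore
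\[
1-|S_n(iy)|^2=\frac{4\im M_n(iy)\,\im\eta}{|M_n(iy)-\bar\eta|^2}\le\frac{4\im\eta}{\im M_n(iy)}\le\frac{4\pi w(x)\,y}{n\lambda_n(x)}.
\]
In the limit, $1-e^{-4\sigma y}\le4\pi w(x)y/\ell$. Dividing by $y$ and letting $y\to0$, we obtain $\ell\le\pi w(x)/\sigma$. This is \eqref{eq:goal}.
\end{proof}

\begin{proof}[\bfseries Proof of Corollary \ref{cor:line}]
(a) The upper bound for $k_n(x,x)/n$ is Corollary \ref{cor:finite}. The lower bound is \eqref{eq:upper} for the interval $\Gamma$ in place of $K$; recall that \eqref{eq:upper} does not use regularity.

Every solution of the recurrence is a linear combination of the $p_j$ and the polynomials of the second kind. Up to a constant factor and a shift of index, the latter are orthonormal for the spectral measure of the Jacobi matrix with its first row and column removed. The Stieltjes transform of that measure is a positive multiple of $-1/m$ plus a real linear polynomial. Its density is therefore positive a.e.\ on $\Sigma$, and Corollary \ref{cor:finite} applies to it as well.

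(b) If $\mu\in\mathbf{Reg}$, then $\nu_n\to\omega$ by \cite[Section 3.6]{ST}, and Theorem \ref{thm:line} applies with $\cN=\N$.

Suppose $\mu\notin\mathbf{Reg}$. One always has $\liminf\kappa_n^{1/n}\ge1/\capa K$. Hence we can choose $\cN$ along which $\nu_n$ converges to some $\nu$ and, in Lemma \ref{lem:dos}, $c>-\log\capa K$. As noted in Section \ref{s4}, $L\ge g$. The function $L-g$ is harmonic in the upper half-plane and has the positive limit $c+\log\capa K$ at infinity, so it is positive there. Harnack's inequality gives
\[
(L-g)(x+iy)\ge y\,(L-g)(x+i),\qquad0<y\le1.
\]
For a.e.\ $x\in\Sigma$ we have $g(x)=L(x)=0$. By Lemma \ref{lem:blow} and symmetry, \eqref{eq:slope} then also holds for $g$ and $\omega$. Dividing the last inequality by $y$ and letting $y\to0$ gives $\nu'(x)>\omega'(x)$. The claim now follows from Theorem \ref{thm:line}.
\end{proof}

\begin{thebibliography}{BERW}
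\bibitem[Avi]{Avi} A. Avila, \emph{On the Kotani--Last and Schr\"odinger conjectures}, J. Amer. Math. Soc. 28 (2015), 579--616.
\bibitem[ALS]{ALS} A. Avila, Y. Last and B. Simon, \emph{Bulk universality and clock spacing of zeros for ergodic Jacobi matrices with absolutely continuous spectrum}, Anal. PDE 3 (2010), 81--108.
\bibitem[Ber]{Ber} R. Berman, \emph{Bergman kernels and local holomorphic Morse inequalities}, Math. Z. 248 (2004), 325--344.
\bibitem[BERW]{BERW} B. Buchecker, B. Eichinger, O. Rubin and A. Wennman, \emph{Chebyshev polynomials on a Jordan arc}, arXiv:2608.13445.
\bibitem[BEZ]{BEZ} B. Buchecker, B. Eichinger and M. Zinchenko, \emph{Asymptotics of $L^r$ extremal polynomials for $0<r\le\infty$ on $C^{1+}$ Jordan regions}, arXiv preprint, February 2025.
\bibitem[BG]{BG} D. L. Burkholder and R. F. Gundy, \emph{Extrapolation and interpolation of quasi-linear operators on martingales}, Acta Math. 124 (1970), 249--304.
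\bibitem[CERZ]{CERZ} J. S. Christiansen, B. Eichinger, O. Rubin and M. Zinchenko, \emph{Weighted residual polynomials on a circular arc}, arXiv:2602.05428.
\bibitem[ELS]{ELS} B. Eichinger, M. Luki\'c and B. Simanek, \emph{An approach to universality using Weyl $m$-functions}, arXiv:2108.01629.
\bibitem[Fin]{Fin} E. Findley, \emph{Universality for locally Szeg\H{o} measures}, J. Approx. Theory 155 (2008), 136--154.
\bibitem[Fre]{Fre} G. Freud, \emph{Orthogonal Polynomials}, Pergamon Press, 1971.
\bibitem[H\"or]{Hor} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem[LS]{LS} Y. Last and B. Simon, \emph{Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Invent. Math. 135 (1999), 329--367.
\bibitem[LL]{LL} E. Levin and D. S. Lubinsky, \emph{$L_p$ Christoffel functions, $L_p$ universality, and Paley--Wiener spaces}, J. Anal. Math. 125 (2015), 243--283.
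\bibitem[Lub]{Lub} D. S. Lubinsky, \emph{Universality limits in the bulk for arbitrary measures on compact sets}, J. Anal. Math. 106 (2008), 373--394.
\bibitem[MNT]{MNT} A. M\'at\'e, P. Nevai and V. Totik, \emph{Szeg\H{o}'s extremum problem on the unit circle}, Ann. of Math. 134 (1991), 433--453.
\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.
\bibitem[Pom]{Pom} Ch. Pommerenke, \emph{Uniformly perfect sets and the Poincar\'e metric}, Arch. Math. 32 (1979), 192--199.
\bibitem[Ran]{Ran} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.
\bibitem[Sim]{Sim} B. Simon, \emph{Weak convergence of CD kernels and applications}, Duke Math. J. 146 (2009), 305--330.
\bibitem[ST]{ST} H. Stahl and V. Totik, \emph{General Orthogonal Polynomials}, Cambridge University Press, 1992.
\bibitem[Tot00]{Tot00} V. Totik, \emph{Asymptotics for Christoffel functions for general measures on the real line}, J. Anal. Math. 81 (2000), 283--303.
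\bibitem[Tot13]{Tot13} V. Totik, \emph{Szeg\H{o}'s problem on curves}, Amer. J. Math. 135 (2013), 1507--1524.
\bibitem[Tot14]{Tot14} V. Totik, \emph{Asymptotics of Christoffel functions on arcs and curves}, Adv. Math. 252 (2014), 114--149.
\end{thebibliography}

\end{document}
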